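\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem*{eulerthm}{Theorem \ref{euler}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\del}{\partial}
\newcommand{\boldhead}[1]{\par\bigskip\noindent{\large\bfseries #1}\par\smallskip\noindent\ignorespaces}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\SO}{SO}
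\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hocolim}{hocolim}
\DeclareMathOperator{\interior}{int}

\title{An action of the diffeomorphism group of the two-sphere\\ on a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mann proved that the identity component of the diffeomorphism group of an odd dimensional sphere has no nontrivial $C^1$ action on a ball, and asked whether an even dimensional sphere can behave differently. We show that it can: $\Diff^\infty_0(S^2)$ acts smoothly and faithfully on the closed ball $B^m$ for all large $m$.

We also extend her theorem from odd dimensional spheres to all closed manifolds of Euler characteristic zero.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold and let $\Diff_0^\infty(M)$ be the identity component of its group of smooth diffeomorphisms. This group is simple (see \cite{Ban}), so each of its actions is trivial or faithful. The familiar actions take place on bundles over $M$ or over its configuration spaces. We ask whether there can also be an action on a closed ball $B^m$.

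When $M$ is a sphere, the cone on $M$ gives an action on a ball by homeomorphisms. For differentiable actions, Mann \cite{Ma} proved that every homomorphism $\Diff_0^\infty(S^{2k-1})\to\Diff^1_0(B^m)$ is trivial. Her paper ends by asking whether any homomorphism $\Diff_0^\infty(S^{2n})\to\Diff^1_0(B^m)$ is nontrivial.

\boldhead{Summary of results}
\textbf{Existence.} Our main result answers this question in the affirmative.

\begin{theorem}\label{main}
For all sufficiently large $m$ there is an injective continuous homomorphism $\Diff_0^\infty(S^2)\to\Diff_0^\infty(B^m)$. The action has no global fixed point.
\end{theorem}

\noindent The subgroup $\Diff_0^\infty(\RP^2)\subset\Diff_0^\infty(S^2)$ therefore acts on $B^m$ as well. We do not decide the case of $S^{2n}$ with $n\ge2$.

\medskip\noindent\textbf{Non-existence.} Mann's proof uses free actions of finite cyclic groups on the sphere. Her conclusion holds without any such symmetry.

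\begin{theorem}\label{euler}
If $M$ is closed and connected and $\chi(M)=0$, then every homomorphism $\Diff_0^\infty(M)\to\Diff^1(B^m)$ is trivial. In particular this holds whenever $\dim M$ is odd.
\end{theorem}

\noindent No continuity is assumed here, and Theorem \ref{main} shows that the hypothesis on $\chi(M)$ cannot be dropped. Theorem \ref{euler} follows quickly from the tools recalled in Section \ref{known}, and we prove it in Section \ref{eulersec}.

\medskip\noindent\textbf{The construction.} The remaining sections prove Theorem \ref{main}, and can be read independently. In Section \ref{natsec} we introduce \emph{natural spaces}, whose points are divisors on the Riemann sphere with some local data. In Section \ref{contrsec} we find a contractible one. In Section \ref{actionsec} we transfer it to the Hilbert scheme of the complexified sphere, and use resolution of singularities to replace it by a compact manifold on which all diffeomorphisms act.

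\section{Actions of diffeomorphism groups: known results}\label{known}

Ghys \cite{Gh} showed that the standard action of $\Diff^\infty_0(S^n)$ has no $C^1$ extension to $B^{n+1}$. Herman showed that $\Diff_0^\infty(S^1)$ has no nontrivial $C^1$ action on $B^2$ (see \cite{Ma}), and Mann's theorem generalizes this. The survey \cite{MT} discusses related problems. Hurtado \cite{Hu} later proved that homomorphisms between groups of $C^\infty$ diffeomorphisms of closed manifolds are continuous. Chen and Mann \cite{CM} classified the orbits of continuous actions. They deduced that a connected manifold of dimension less than $2\dim M$ with a nontrivial continuous $C^1$ action of $\Diff_0^\infty(M)$ fibers over $M$. By Theorem \ref{main}, in large dimensions such a manifold can even be compact and contractible.

We will use the following statements in the next section. Write $G=\Diff_0^\infty(M)$, and fix a metric $d$ giving the $C^\infty$ topology.

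\begin{enumerate}[i)]
\item (Militon \cite{Mi}, after Avila.) There are positive sequences $\epsilon_n$ and $k_n$ such that any sequence $h_n\in G$ with $d(h_n,\mathrm{id})\le\epsilon_n$ lies in a finitely generated subgroup in which $h_n$ has word length at most $k_n$.
\item (Haller--Rybicki--Teichmann \cite{HRT}, after Herman.) There are $g_1,\dots,g_r\in G$ and continuous maps $\sigma_i$ from a neighborhood of the identity to $G$, with $\sigma_i(\mathrm{id})=\mathrm{id}$ and $h=\prod_i[\sigma_i(h),g_i]$.
\item (Repov\v{s}--\v{S}\v{c}epin \cite{RS}.) A compact group acting faithfully by Lipschitz homeomorphisms on a connected Riemannian manifold is a Lie group.
\item (Chen--Mann \cite{CM}.) For a continuous action of $G$ on an $m$-dimensional CW complex, the stabilizer of a point that is not globally fixed preserves a nonempty set of at most $m$ points of $M$.
\item (Chen--Mann \cite{CM}.) If $\dim M\ge3$, a continuous action of $G$ by $C^1$ diffeomorphisms on a connected manifold without boundary is trivial if it has a global fixed point.
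\end{enumerate}

\section{Manifolds of Euler characteristic zero}\label{eulersec}

\begin{eulerthm}
If $\chi(M)=0$, then every homomorphism $\phi:G\to\Diff^1(B^m)$ is trivial.
\end{eulerthm}

\begin{proof}
The group $G$ contains infinitely many pairwise commuting nonabelian subgroups, hence an infinite descending chain of centralizers. So it is not linear, and by simplicity all of its finite dimensional representations are trivial.

We first show that $\phi$ is continuous. As in \cite{Hu}, the image of some neighborhood of the identity is uniformly bi-Lipschitz. Otherwise we could choose $h_n$ as in (i) so that $\phi(h_n)$ has bi-Lipschitz constant greater than $n^{k_n}$, whereas (i) bounds this constant by $C^{k_n}$. Let $\Gamma$ be the intersection of the closures in $\Homeo(B^m)$ of the sets $\phi(U)$, where $U$ runs over the neighborhoods of the identity. This is a compact group normalized by $\phi(G)$, and it is a Lie group by (iii).

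The action of $G$ on the Lie algebra of $\Gamma$ and on $\pi_0\Gamma$ is trivial. The automorphisms of $\Gamma$ that are trivial on both form an abelian group, so $\phi(G)$ centralizes $\Gamma$. If $h_n\to\mathrm{id}$, then along a subsequence each $\phi(\sigma_i(h_n))$ converges to an element of $\Gamma$, and (ii) gives $\phi(h_n)\to\mathrm{id}$ along that subsequence. Thus $\phi$ is continuous for the $C^0$ topology. It is then continuous for the $C^1$ topology, by the closed graph theorem for Polish groups.

Next, (v) also holds in our situation when $\dim M\le2$. In that case $M$ is a circle, torus or Klein bottle, so $G$ has a nontrivial element of finite order. This element has trivial derivative at a global fixed point, and so acts trivially.

Suppose that $\phi$ is nontrivial. By (v) it has no global fixed point in the interior of $B^m$. If it had one on the boundary, it would fix the boundary pointwise, with trivial derivative. Extending the action by the identity to $\R^m$ would then contradict (v).

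Finally, let $f$ be the time $\epsilon$ map of a nowhere zero vector field on $M$. For small $\epsilon>0$ it has no periodic point of period at most $m$. By (iv), $\phi(f)$ has no fixed point, which contradicts Brouwer's theorem.
\end{proof}

\section{Natural spaces}\label{natsec}

Regard $S^2$ as the Riemann sphere, and $\Sym^kS^2$, for $k\ge1$, as the space of effective divisors of degree $k$. For such a divisor $D$, let $\mathcal O_D$ be its $k$-dimensional algebra of functions and let $V_D$ be the dual space. If $D\le D'$ then $V_D\subset V_{D'}$.

A \emph{tensor bundle} $E\to\Sym^kS^2$ is a finite direct sum of tensor powers $V^{\otimes j}$, $j\ge0$, taken over $\R$. A \emph{germ} at $D$ is an injective holomorphic map $\psi$ from a neighborhood of $\supp D$ to $S^2$. It induces an isomorphism $E_D\to E_{\psi D}$.

\begin{definition}
A \emph{natural space} of degree $k$ is a semialgebraic subset $X$ of a tensor bundle over $\Sym^kS^2$ that is invariant under all germs. The \emph{mass} of a point $x\in X$ over $D$ is the probability measure $\mu(x)=D/k$.

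A \emph{natural map} is a continuous semialgebraic map $f$ that satisfies $\supp\mu(f(x))\subset\supp\mu(x)$ and commutes with germs. It is \emph{balanced} if $\mu\circ f=\mu$.
\end{definition}

Using $V_D\subset V_{lD}$, we may replace the degree by any multiple without changing the mass.

\begin{lemma}\label{operations}
Let $X$ and $X'$ be natural spaces.
\begin{enumerate}[a)]
\item For any rational $0<a<1$, the product $X\times X'$ is a natural space with mass $a\mu(x)+(1-a)\mu(x')$.
\item The quotient of $X$ by a finite group $\Gamma$ of balanced automorphisms is a natural space with the induced mass.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), adjust the degrees to have ratio $a:1-a$. Send the pair $(D,x),(D',x')$ to the point $(\mathrm{tr}_D,x,x')$ over $D+D'$, where $\mathrm{tr}_D\in V_D\subset V_{D+D'}$ is the trace. The values of $\mathrm{tr}_D$ on the idempotents of $\mathcal O_{D+D'}$ determine $D$. So this map is injective on the product of the ambient bundles. It is also proper, hence an embedding.

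For (b), send $x$ to the power sums $\sum_{\gamma}(\gamma x)^{\otimes j}$, $1\le j\le|\Gamma|$, over the same divisor. Power sums give a closed embedding of the fiberwise $|\Gamma|$-th symmetric power of a vector bundle, so this embeds $X/\Gamma$.
\end{proof}

A \emph{diagram} is a family of natural spaces $X_p$ indexed by a finite poset $I$, with transitive natural maps $X_p\to X_q$ for $p\le q$. We write these maps as $x\mapsto x_q$. Its homotopy colimit is glued from the spaces $X_p\times\Delta^\sigma$, where $\sigma$ is a chain with least element $p$.

\begin{lemma}\label{balanced}
If all maps in a diagram are balanced, then its homotopy colimit is homotopy equivalent to a natural space.
\end{lemma}

\begin{proof}
Make all degrees equal. Send $(x,t)\in X_p\times\Delta^\sigma$ to the point $(t_q,t_qx_q)_{q\in I}$ over the divisor of $x$, with zero entries for $q\notin\sigma$. This gives a continuous bijection from the homotopy colimit onto a natural space.

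For $s\in[0,1]$, replace each $t_q$ by $\max(t_q-\frac{s}{2|I|},0)$ and renormalize. This homotopy is continuous in both topologies. At $s=1$ it is continuous as a map from the natural space to the homotopy colimit, because locally it factors through a single $X_p\times\Delta^\sigma$. So it provides a homotopy inverse.
\end{proof}

\boldhead{Balancing a diagram}
Our diagrams will contain projections that forget points, and these are not balanced. We can repair this when the mass comes in pairs of distinct points.

We identify $\Sym^lZ$ with the probability measures on $Z$ whose weights lie in $\frac1l\Z$. A measure-valued function on $Z$ is extended to measures by averaging. Let $\tilde\Lambda$ be the natural space of ordered pairs of distinct points of $S^2$, let $r$ reverse the order, and put $\Lambda=\tilde\Lambda/r$. The inclusion of antipodal pairs is a homotopy equivalence $\RP^2\to\Lambda$.

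A natural space $X$ is \emph{paired} if it has a balanced map $\nu:X\to\Sym^l\Lambda$ for some $l$. Invariant semialgebraic subsets of paired spaces are paired. By averaging, so are their products and finite quotients.

Put $\Omega=(\Sym^2\tilde\Lambda)/r$, where $r$ acts on both pairs at once. It has a projection $\nu:\Omega\to\Sym^2\Lambda$ and a diagonal map $\delta:\Lambda\to\Omega$, and $\nu(\delta(y))$ is the point mass at $y$. For $x\in S^2$ let $U_x=\{(a,b)\in\tilde\Lambda: a\ne x\}$, and set
$$C_x=\big(\Sym^2U_x\cup\Sym^2(rU_x)\big)/r\ \subset\ \Omega .$$
Since $U_x\cup rU_x=\tilde\Lambda$, every $C_x$ contains $\delta(\Lambda)$.

\begin{lemma}\label{Cx}
The space $C_x$ is contractible.
\end{lemma}

\begin{proof}
Take $x=\infty$ and put $A=U_x\cap rU_x$. A partition of unity whose two members are exchanged by $r$ shows that $C_x$ is homotopy equivalent to
$$\hocolim\big(\Sym^2U_x\leftarrow\Sym^2A\to(\Sym^2A)/r\big).$$
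The map $(a,b)\mapsto a-b$ is an equivariant homotopy equivalence $A\to\C^*$, where $r$ acts on $\C^*$ by $-1$. Sum and product identify $\Sym^2\C^*$ with $\C\times\C^*$, and $r$ acts only on the first factor. So the right hand arrow is a homotopy equivalence. As $U_x\cong\C^2$, the left hand space is contractible.
\end{proof}

\begin{proposition}\label{balancing}
The homotopy colimit of any diagram of paired spaces is homotopy equivalent to a natural space.
\end{proposition}

\begin{proof}
Let $C=\{(x,c):c\in C_x\}\subset S^2\times\Omega$. This is a natural space, and an $\SO(3)$-equivariant bundle over $S^2$ with contractible fibers. So it has a section, to which it deforms fiberwise. The same is then true of $\Sym^lC\to\Sym^lS^2$. For $c\in\Sym^lC$, write $c_1$ and $c_2$ for its marginals on $S^2$ and $\Omega$. For a multiple $l_p$ of the degree of $X_p$, put
$$\hat X_p=\{(x,c)\in X_p\times\Sym^{l_p}C:\ c_1=\mu(x)\}.$$
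The projection $\hat X_p\to X_p$ is a pullback of $\Sym^{l_p}C\to\Sym^{l_p}S^2$, so it is a homotopy equivalence.

Let $n=|I|+1$ and $n_p=\#\{s:s\ge p\}$. Define a probability measure on $\Lambda$ by
$$\hat\nu(x,c)=\frac1n\sum_{s\ge p}\nu(x_s)+\Big(1-\frac{n_p}n\Big)\nu(c_2).$$
Embed $\hat X_p$ in $\prod_{s\ge p}X_s\times\Sym^{l_p}(S^2\times\Omega)$. Use Lemma \ref{operations} to give weight $\frac1{2n}$ to each of $x_p$ and $c_1$, weight $\frac1n$ to each $x_s$ with $s>p$, and the remaining weight to $c_2$. This makes $\hat X_p$ a natural space with mass $\mu(\hat\nu(x,c))$.

For $p<q$, the equation
$$\hat\nu(x,c)=\frac1n\sum_{s\ge q}\nu(x_s)+\Big(1-\frac{n_q}n\Big)\theta$$
defines a probability measure $\theta$ on $\Lambda$. We define $\hat X_p\to\hat X_q$ by
$$(x,c)\mapsto\big(x_q,\ \mu(x_q)\times\delta_*\theta\big).$$
The product measure is supported in $S^2\times\delta(\Lambda)\subset C$. It lies in $\Sym^{l_q}C$ if we choose the integers $l_q$ successively, each sufficiently divisible.

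This map is natural and preserves $\hat\nu$, so it is balanced. Its value depends only on $x_q$ and $\hat\nu(x,c)$, so these maps are transitive. They commute with the projections $\hat X_p\to X_p$, so the two diagrams have equivalent homotopy colimits. Now apply Lemma \ref{balanced}.
\end{proof}

\section{A contractible natural space}\label{contrsec}

In this section we prove the following.

\begin{proposition}\label{contractible}
There exists a contractible natural space.
\end{proposition}

The group $\SO(3)$ acts without fixed points on every natural space. Oliver \cite{Ol1,Ol2} constructed fixed point free actions of $\SO(3)$ on discs, and the complex $L$ below is modeled on his construction. We first rewrite it in terms of incidence of points and lines in $\RP^2$, and then realize that incidence relation by natural spaces.

\boldhead{A mod 2 acyclic space}
For a space $Y$, let $J_jY$ be the quotient of the $j$-fold join $Y*\dots*Y$ by the symmetric group $\Sigma_j$. Suppose that we have maps
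$$Y\xleftarrow{\ \alpha\ }R\xrightarrow{\ \beta\ }Y^*,$$
where $\beta$ is a fiber bundle. Let $J_2\beta\to Y^*$ be the bundle obtained by applying $J_2$ to each fiber. Put
$$A(\alpha,\beta)=\hocolim\big(J_3Y\leftarrow J_2\beta*Y\to Y^**Y\big).$$
The left arrow is the map $J_2\beta*Y\to J_2Y*Y$ induced by $\alpha$, followed by the quotient map to $J_3Y$.

In the \emph{standard example}, $Y$ is the space of lines in $\R^3$, $Y^*$ is the space of planes, $R$ is the space of flags, and $\alpha$ and $\beta$ are the projections.

\begin{lemma}\label{acyclic}
In the standard example, $A(\alpha,\beta)$ is mod 2 acyclic.
\end{lemma}

\begin{proof}
Consider the subgroups $H_1=\OO(1)\wr\Sigma_3$, $H_2=\OO(2)\times\OO(1)$ and $H_{12}=H_1\cap H_2$ of $\OO(3)$, and put
$$L=\hocolim\big(\OO(3)/H_1\leftarrow\OO(3)/H_{12}\to\OO(3)/H_2\big).$$
The three spaces are $\SO(3)/\Sigma_4$, $\SO(3)/D_4$ and $\RP^2$, where $D_4$ is dihedral of order $8$. Their first integral homology groups are $\Z/2$, $(\Z/2)^2$ and $\Z/2$.

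With $\Z/2$ coefficients, the sum of the cohomology groups of the outer spaces maps isomorphically to that of the middle space in each positive degree. In degree one, the two nontrivial characters of $D_4$ that occur differ on a quarter turn. Degree two follows, because the Bockstein $H^1\to H^2$ is bijective for all three spaces. In degree three, the left arrow is a covering of degree $3$. So $L$ is mod 2 acyclic.

By Smith theory \cite[III.7]{Br}, the quotient $\OO(1)\backslash L$ is also mod 2 acyclic. The quotient $\OO(2)\backslash L$ is contractible, since its three pieces $S^2/H_1$, $S^2/H_{12}$ and $S^2/H_2$ are two triangles and an interval.

Let $\OO(3)$ act on the right on the unit sphere $S^8$ of $3\times3$ matrices. The quotient $S^8/\OO(3)$ is the convex set of positive semidefinite symmetric matrices of trace one. The stabilizers are conjugate to $1$, $\OO(1)$ and $\OO(2)$. By the Vietoris--Begle theorem, $S^8\times_{\OO(3)}L$ is therefore mod 2 acyclic. Viewing a matrix as a triple of columns gives
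$$S^8\times_{\OO(3)}L=\hocolim\big(J_3Y\leftarrow J_2Y*Y\to K*Y\big),$$
where $K=S^5/\OO(2)$ is the space of positive semidefinite matrices of trace one and rank at most two.

Let $\tilde K$ be the space of pairs consisting of an element of $K$ and a plane containing its image. It is a disc bundle over $Y^*$, and $J_2\beta=J_2Y\times_K\tilde K$. Each fiber of the map
$$\hocolim\big(J_2Y\leftarrow J_2\beta\to\tilde K\big)\longrightarrow K$$
is the join of a fiber of $J_2Y\to K$ with a fiber of $\tilde K\to K$. In rank one the former is an arc, and in rank two the latter is a point. So this map is a homology isomorphism. Joining with $Y$ and pasting the two homotopy pushouts, we see that $A(\alpha,\beta)$ has the homology of $S^8\times_{\OO(3)}L$.
\end{proof}

\boldhead{A natural projective plane}
The next construction uses the fact that a M\"obius involution is determined by its restriction to a suitable divisor of degree two.

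Let $\tilde Y$ be the space of triples $(\iota,D,h)$, where $\iota$ is a M\"obius transformation of order two, $D=x_1+x_2$ is a divisor with $\iota x_1\ne x_2$, and $h\in V_D\otimes_\R V_D$ is symmetric and positive definite. Let $Y$ be its quotient by the involution
$$(\iota,D,h)\mapsto(\iota,\iota D,\iota_*h).$$
Let $\alpha:R\to Y$ be the inclusion of the subset where $D=2x$ is a double point, and define $\beta:R\to\Lambda$ by $\beta(\iota,2x,h)=\{x,\iota x\}$.

\begin{lemma}\label{plane}
The spaces $Y$ and $R$ are paired natural spaces, and $\alpha$ and $\beta$ are natural maps.
\end{lemma}

\begin{proof}
A pair $(\iota,D)$ gives an isomorphism of schemes $\varphi:D\to D'=\iota D$ with $\varphi x_1\ne x_2$ and $\varphi x_2\ne x_1$. We claim that every such isomorphism comes from exactly one involution. If $x_1\ne x_2$, the divisors $x_1+\varphi x_1$ and $x_2+\varphi x_2$ are disjoint. They span a pencil without base points, and $\iota$ must be the deck transformation of the associated double cover. If $x_1=x_2$, we may assume that $D=2\cdot0$ and $D'=2\cdot\infty$. Then $\iota(z)=c/z$, where $c\in\C^*$ is determined by the derivative of $\varphi$.

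The involution depends continuously on $\varphi$. Indeed, its graph is the zero set of a symmetric bilinear form on $\C^2$. Vanishing on the graph of $\varphi$ imposes two linear conditions on such forms. These vary continuously with $\varphi$, and they are independent by the uniqueness just proved.

So $\tilde Y$ is the space of quadruples $(D,D',\varphi,h)$ satisfying the two inequalities above, and this description is invariant under germs. We record a quadruple by the tensors $\mathrm{tr}_D$, $h$ and $(1\otimes\varphi_*)h$ over $D+D'$. Since $h$ is nondegenerate, this is an embedding, and $\tilde Y$ is a natural space. The involution sends a quadruple to $(D',D,\varphi^{-1},\varphi_*h)$, so it is balanced. Hence $Y$, $R$, $\alpha$ and $\beta$ are natural. The two pairs $\{x_1,\varphi x_2\}$ and $\{x_2,\varphi x_1\}$ define a balanced map $Y\to\Sym^2\Lambda$.
\end{proof}

\boldhead{Proof of Proposition \ref{contractible}}
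We first express $A(\alpha,\beta)$ as the homotopy colimit of a diagram. Subdivide the triangle of join coordinates $(t_1,t_2,t_3)$ barycentrically. The spaces $J_3Y$, $J_2\beta*Y$ and $\Lambda*Y$ lie respectively over the subcomplex $\{t_1\ge t_2\ge t_3\}$, the subcomplex $\{t_1\ge t_2\}$, and the interval $\{0\le t_3\le1\}$. Over each open simplex the fiber is a fixed product of one or more of the spaces
\begin{equation}\label{pieces}
\Sym^jY\ \ (j=1,2,3),\qquad R,\qquad R\times_\Lambda R,\qquad (R\times_\Lambda R)/\Sigma_2,\qquad \Lambda .
\end{equation}
Passing to a face forgets or symmetrizes factors. So each of the three spaces is the homotopy colimit of a diagram of paired spaces, indexed by a poset of simplices.

The two arrows defining $A(\alpha,\beta)$ come from maps of these posets together with natural maps of fibers. A double mapping cylinder of such arrows is again a homotopy colimit over a finite poset, namely the Grothendieck construction \cite{Th}. The same reasoning applies to
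$$A(\alpha,\beta)*\Lambda=\hocolim\big(A(\alpha,\beta)\leftarrow A(\alpha,\beta)\times\Lambda\to\Lambda\big).$$
By Proposition \ref{balancing}, this join is homotopy equivalent to a natural space. It remains to show that it is contractible, which we do by comparison with the standard example.

For fixed $\iota$, the admissible divisors form the complement of a line in $\Sym^2S^2=\mathbb{CP}^2$. This is an affine plane on which $\iota$ acts affinely. The tensors $h$ form a convex cone. Contracting first $h$ and then $D$, equivariantly, shows that $Y$ is homotopy equivalent to the space of involutions. That space deformation retracts to the $\RP^2$ of half turns. We obtain a homotopy equivalence $e:Y\to\RP^2$.

The map $\beta$ is a fiber bundle, since it is M\"obius equivariant. Its fiber over $\{0,\infty\}$ is the product of $\{z\mapsto c/z\}\cong\C^*$ with a convex cone. Send a flag $\ell\subset\Pi$ to the point $(\iota,2x,h)\in R$, where $\iota$ is the half turn about $\ell$, $x$ is a unit normal to $\Pi$, and $h$ comes from an $\SO(3)$-invariant metric on $V$. This is a bundle map covering the homotopy equivalence $\Pi\mapsto\{\pm x\}$. On fibers it is the inclusion of the circle $|c|=1$, hence a homotopy equivalence. Its composition with $e\circ\alpha$ sends the flag to $\ell$.

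These maps give a zigzag from the standard example to ours, which induces homotopy equivalences on all the pieces \eqref{pieces}. By Lemma \ref{acyclic}, $A(\alpha,\beta)$ has the homotopy type of a finite mod 2 acyclic complex. Its reduced integral homology is therefore finite of odd order, while that of $\Lambda$ is $\Z/2$. By the K\"unneth formula their join is acyclic. A join of connected spaces is simply connected, so it is contractible. \qed

\section{From natural spaces to smooth actions}\label{actionsec}

Fix a contractible natural space $X\subset E$ of degree $k\ge2$. Diffeomorphisms of $S^2$ do not act smoothly on $\Sym^kS^2$, so we need a different ambient space.

Let $Q=\{q\in\C^3:q\cdot q=1\}$ be the complexified sphere, and let $\g$ be the Lie algebra of real polynomial vector fields on $S^2$. A \emph{$\g$-variety} is a real algebraic variety with a homomorphism $\xi\mapsto\hat\xi$ from $\g$ to its algebraic vector fields. From now on, \emph{invariant} means invariant under the local flows of these fields. We regard complex varieties as real varieties by restriction of scalars. Elements of $\g$ extend holomorphically to $Q$, so the Hilbert scheme $\Hilb^kQ$ of subschemes of length $k$ is a $\g$-variety. So is the bundle over it built from $V_Z=\mathcal O_Z^*$ by the formula that defines $E$.

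We use canonical resolution of singularities in the following form \cite{BM,Ko}.

\begin{enumerate}[a)]
\item A $\g$-variety has a proper resolution by a smooth $\g$-variety, which is an isomorphism over the smooth locus.
\item Let $\mathcal J$ be a nonzero ideal sheaf preserved by $\g$ on a smooth irreducible $\g$-variety. There is a proper birational map from a smooth $\g$-variety, an isomorphism away from the zeros of $\mathcal J$, under which $\mathcal J$ becomes the ideal of a divisor with simple normal crossings support.
\end{enumerate}
The vector fields lift because the canonical centers are preserved by local analytic isomorphisms, and hence by local flows. This observation is also used in \cite{GKK}.

\boldhead{Moving to the Hilbert scheme}
Let $\mathcal H\subset\Hilb^kQ$ be the smooth irreducible open set of curvilinear subschemes, that is, of those $Z$ that are abstractly isomorphic to a divisor $D$ on $S^2$. Let $\mathcal E$ be our bundle restricted to $\mathcal H$. Every isomorphism between divisors is induced by a germ. So transporting the fiber $X_D$ along any isomorphism $D\cong Z$ gives the same subset of $\mathcal E_Z$. These subsets form an invariant semialgebraic set $X^\sharp\subset\mathcal E$.

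\begin{lemma}\label{tube}
There is a smooth $\g$-variety $P$ containing $\mathcal E$ as a dense open set, an equivariant morphism $\sigma:P\to\Sym^kQ$ extending the cycle map, and a compact invariant semialgebraic set $T\subset P(\R)$, such that
\begin{enumerate}[i)]
\item $\sigma(T)\subset\Sym^kS^2$, and
\item $T$ has a basis of open semialgebraic neighborhoods $U$ for which $X^\sharp\cap U$ is contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with subschemes of length two. Let $\Sigma\subset\Hilb^2Q$ consist of the pairs of distinct points of $S^2$, together with the double points at $x\in S^2$ whose tangent line is spanned by a vector
$$c=a+ib,\qquad a,b\in T_xS^2,\qquad \det(x,a,b)\le0 .$$
This set is invariant. It is closed, because real pairs can only collide in real directions. So it is compact, by properness of the cycle map.

Put $L_x=\{v+i\,x\times v:v\in T_xS^2\}$. The lines $x+L_x$ form one of the rulings of $Q$. The corresponding projection $\rho:Q\to S^2$ is a holomorphic bundle of affine lines, for the complex structure $v\mapsto x\times v$. If $\pi_x:\C^3\to L_x$ is the Hermitian projection, the inequality above is equivalent to $\sqrt2\,|\pi_xc|\le|d\rho(c)|$.

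Call a subscheme \emph{transverse} if $\rho$ embeds it. A transverse subscheme of length $j$ is a section of $\rho$ over a divisor of degree $j$. These subschemes form an open set in $\Hilb^jQ$, which is an affine bundle over $\Sym^jS^2$.

Let $Z$ be transverse with cycle $q_1+q_2$, and put $x_i=\rho(q_i)$. If $Z$ is reduced, let $c=(q_1-q_2)/|x_1-x_2|$. Otherwise let $c$ be a tangent vector to $Z$ with $|d\rho(c)|=1$. Up to a complex scalar of modulus one, $c$ depends continuously on $Z$: in a conformal coordinate on $S^2$, it is a divided difference of the section times a continuous positive factor depending only on $x_1+x_2$. Hence
$$\lambda(Z)=\max_{i=1,2}\ \max\big(|q_i-x_i|,\ \sqrt2\,|\pi_{x_i}c|-1\big)$$
is continuous, semialgebraic and convex on each affine fiber. A real unit vector $c$ satisfies $\sqrt2\,|\pi_xc|\le1$, so the zero set of $\lambda$ is $\Sigma$. This set is compact and meets every fiber. By convexity, the sets $\{\lambda<\epsilon\}$ form a basis of neighborhoods of $\Sigma$.

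Now let $Z\in\mathcal H$ have cycle $q_1+\dots+q_k$. For $i<j$ it has a unique subscheme $Z_{ij}$ with cycle $q_i+q_j$. This defines an equivariant map
$$\kappa:\mathcal H\to\Sym^{\binom k2}(\Hilb^2Q).$$
It is a morphism. Indeed, locally on $\mathcal H$ we can write $Z$ as the image of $\{\prod(z-z_i)=0\}$ under a polynomial curve, and then $Z_{ij}$ is the image of $\{(z-z_i)(z-z_j)=0\}$.

Take the closure of the graph of $\kappa$ in $\Hilb^kQ\times\Sym^{\binom k2}(\Hilb^2Q)$. Pull our bundle back to it, form its real projective completion, and resolve singularities. The result is $P$. The map $\kappa$ extends to a proper equivariant map on $P$. Let $T$ be the preimage of $\Sym^{\binom k2}\Sigma$, and let $U_\epsilon$ be the preimage of $\Sym^{\binom k2}\{\lambda<\epsilon\}$. Then (i) holds, and the $U_\epsilon$ form a basis of neighborhoods of $T$.

Put $\mathcal H_\epsilon=\{Z\in\mathcal H:\lambda(Z_{ij})<\epsilon\text{ for all }i<j\}$. A subscheme is transverse when all its subschemes of length two are. So $\mathcal H_\epsilon$ is an open subset of an affine bundle over $\Sym^kS^2$, and its fibers are convex. They are also nonempty: over a given divisor, take a section with real support that is tangent to the conjugate line $\overline{L_x}$ at each multiple point $x$. Thus $\mathcal H_\epsilon$ has a continuous section, to which it deforms fiberwise. Since $\rho$ gives an isomorphism $Z\cong\rho(Z)$, we conclude that
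$$X^\sharp\cap U_\epsilon\cong X\times_{\Sym^kS^2}\mathcal H_\epsilon\simeq X. \qedhere$$
\end{proof}

\boldhead{A compact contractible manifold}
Regular neighborhoods in $P$ need not be invariant. We obtain invariant substitutes in the boundary of a real oriented blow-up, a construction that goes back to A'Campo \cite{AC}. We need the following form of the Vietoris theorem.

\begin{lemma}\label{vietoris}
Let $\pi:W'\to W$ be a proper semialgebraic map between semialgebraic topological manifolds with boundary. Suppose that $\pi^{-1}(\interior W)=\interior W'$ and that $\pi$ is a homeomorphism of the interiors. If $A\subset W$ is semialgebraic and contractible, then so is $\pi^{-1}A$.
\end{lemma}

\begin{proof}
A semialgebraic subset of a semialgebraic set has an open semialgebraic neighborhood into which it includes as a homotopy equivalence. To find one, triangulate, subdivide barycentrically, and take the open stars of the barycenters of the open simplices of the subset.

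Choose such a neighborhood $O'$ of $\pi^{-1}A$. Then choose such a neighborhood $O$ of $A$ in the open set $W\setminus\pi(W'\setminus O')$. The manifolds $\pi^{-1}O$ and $O$ have homeomorphic interiors, so $\pi^{-1}O$ is contractible. The homotopy equivalence $\pi^{-1}A\to O'$ factors through it.
\end{proof}

Write $t$ for the coordinate on $\mathbb A^1$, on which $\g$ acts trivially. A \emph{model} is a smooth $\g$-variety $P'$ with a proper equivariant birational map to $P\times\mathbb A^1$, which is an isomorphism over $t\ne0$, and such that $\{t=0\}\subset P'$ has simple normal crossings support $\bigcup\mathcal D_a$.

Cut $P'(\R)$ along the hypersurfaces $\mathcal D_a(\R)$, and let $W$ be the closure of $\{t>0\}$ in the result. Thus $W$ is glued from the local closed orthants inside which $t>0$. It is a semialgebraic manifold with corners, and the map $\pi:W\to P(\R)\times[0,\infty)$ satisfies the hypotheses of Lemma \ref{vietoris}. The \emph{facets} of $W$ are the connected components of the preimages of the $\mathcal D_a$. The fields $\hat\xi$ are tangent to all facets.

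A union of facets is a topological manifold with boundary, since locally it has the form $\del[0,\infty)^a\times[0,\infty)^b\times\R^c$. Its interior consists of the points that lie on no other facets.

\begin{lemma}\label{facets}
For some model, $W$ has a compact contractible union of facets $N$ with $\pi(N)\subset T\times0$.
\end{lemma}

\begin{proof}
We identify $P$ with $P\times0$. Put $P_0=P$, and let $P_{i+1}$ be the Zariski closure of the union of the frontiers of $X^\sharp\cap P_i(\R)$ and $T\cap P_i(\R)$ in $P_i(\R)$. The dimension drops at each step, so the sequence ends with the empty set. Each $P_i$ is invariant, so its ideal $\mathcal I_i$ is preserved by $\g$. Each of $X^\sharp$ and $T$ meets $(P_i\setminus P_{i+1})(\R)$ in a union of connected components.

Apply (b) to the ideal $\prod_i(\mathcal I_i+(t))$ to obtain a model. Each factor becomes invertible, because the product does. So each $\pi^{-1}P_i$ is a union of facets. Define the \emph{level} of a facet to be the largest $i$ such that it lies in $\pi^{-1}P_i$. The interior of a facet of level $i$ maps into a single component of $(P_i\setminus P_{i+1})(\R)$. Any point $w\in\del W$ maps into the same component as the interior of a facet of maximal level among those containing $w$.

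For $A=X^\sharp$ or $A=T$, let $N_A$ be the union of the facets whose interiors map into $A$. The previous paragraph gives
$$\interior N_A\subset\pi^{-1}A\subset N_A .$$
Since $T$ is compact, $N_T=\pi^{-1}T$, and this set is compact.

Let $U$ be as in Lemma \ref{tube}. By Lemma \ref{vietoris}, $\pi^{-1}(X^\sharp\cap U)$ is contractible. It lies between the manifold $N_{X^\sharp}\cap\pi^{-1}U$ and its interior, so that manifold is contractible too. As $U$ varies, these manifolds form a basis of neighborhoods in $N_{X^\sharp}$ of the compact polyhedron $N_0=N_{X^\sharp}\cap N_T$. Thus $N_0$ is a retract of a contractible space, and is contractible.

The set $N_0$ is a union of facets and of components of intersections of two facets. Apply (b) again, to the product of $(t)$ with the ideals of all the intersections $\mathcal D_a\cap\mathcal D_b$. The new manifold with corners maps properly to the old one, since each local orthant maps into an orthant. The preimage $N$ of $N_0$ is a union of facets. It is compact, and it is contractible by Lemma \ref{vietoris}.
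\end{proof}

\boldhead{From polynomial to smooth vector fields}
Fix $P'$, $W$ and $N$ as in Lemma \ref{facets}. We now use the fact that $N$ lies over cycles supported on the real sphere.

\begin{lemma}\label{extend}
For each facet $F\subset N$, the map $\xi\mapsto\hat\xi|_F$ extends to a continuous Lie algebra homomorphism from all smooth vector fields on $S^2$ to smooth vector fields on $F$. For each smooth $\xi$, the resulting fields are the restrictions of one smooth field on $W$ tangent to all facets.
\end{lemma}

\begin{proof}
We claim that for every $j$ there are constants $C$ and $a$ with
\begin{equation}\label{estimate}
\|\hat\xi\|_{C^j(F)}\le Cd^{\,a}\,\|\xi\|_{C^0(S^2)}\qquad\text{for all }\xi\in\g\text{ of degree at most }d .
\end{equation}

For a polynomial $h$ on $Q$, let $\tau(h)=\sum_ih(q_i)$, a function on $\Sym^kQ$. Then $\hat\xi\,\tau(h)=\tau(\xi h)$. Choose $2k$ such functions that are local coordinates at a generic point, and let $f_1,\dots,f_{4k}$ be their real and imaginary parts. For reduced $Z$, the space $V_Z$ has a basis of point evaluations. This gives $\mathcal E$ a flat algebraic connection over the reduced locus, for which $\hat\xi$ is horizontal. Since also $\hat\xi t=0$, we have
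$$\hat\xi=\sum_l(\hat\xi f_l)\,r_l$$
on $P'$, for rational vector fields $r_l$ that do not depend on $\xi$.

Normalize $\|\xi\|_{C^0}=1$. Every point of $Q$ has the form $u\cos(is)+v\sin(is)$, with $s$ real and $u,v$ real and orthonormal. On the great circle through $u$ and $v$, a polynomial of degree $d$ is a trigonometric polynomial of degree $d$. So its value at that point is at most $e^{d|s|}$ times its supremum on $S^2$. Hence, for fixed $h$, the function $\xi h$ is bounded independently of $d$ and $\xi$ on the set of points whose coordinates have imaginary parts at most $1/d$.

Work in a small chart of $P'(\C)$, and let $w$ be a point of it in the image of $N$. A complex point of $P'$ determines two cycles on $Q$, which are conjugate if the point is real. At $w$ both are supported on $S^2$. The roots of a monic polynomial of degree $k$ are locally H\"older of exponent $1/k$ in its coefficients. So the functions $\hat\xi f_l$ are uniformly bounded on the complex ball about $w$ of radius $\eta=cd^{-k}$, for a small constant $c$.

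Let $g$ be a common denominator of the $r_l$ in the chart. Then $|g\hat\xi|\le C$ on this ball, and $\hat\xi$ is holomorphic. By Weierstrass preparation, we may take $g$ to be a monic polynomial of some degree $e$ in the first coordinate. Around each point of the ball of radius $\eta/2$ there is then a circle in that direction, of radius at most $\eta/2$, on which $|g|\ge c'\eta^e$. The maximum principle gives $|\hat\xi|\le C\eta^{-e}$ on the smaller ball. Cauchy's estimates bound the derivatives of order $j$ at $w$ by $C\eta^{-e-j}$. Finitely many charts suffice, so this proves \eqref{estimate}.

Expand the components of a smooth field $\xi$ in spherical harmonics, and project each term to $TS^2$. This writes $\xi=\sum\xi_d$, with $\xi_d\in\g$ of degree at most $d+2$. For each $b$, the quantities $(1+d)^b\|\xi_d\|_{C^0}$ are bounded by a constant times a fixed $C^r$ norm of $\xi$. By \eqref{estimate}, the series $\sum\hat\xi_d$ defines the continuous extension. The bracket relations, tangency to faces, and agreement on intersections of facets all pass to the limit.

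For the last assertion, work in a corner chart in which $N=\bigcup_{i\in I}\{u_i=0\}$. Extend each component $f$ of the field by $\sum_{\emptyset\ne J\subset I}(-1)^{|J|+1}f\circ\mathrm{pr}_J$, where $\mathrm{pr}_J$ sets the coordinates in $J$ to zero. This preserves tangency to every facet. Then use a partition of unity.
\end{proof}

\boldhead{Smoothing the corners}
The next lemma adapts to corners the gluing method of Parkhe \cite{Pa}, which is based on work of Tsuboi. A related smoothing of A'Campo's space appears in \cite{FP}.

\begin{lemma}\label{smooth}
Let $W$ be a manifold with corners with finitely many embedded facets, and let $N$ be a compact union of facets. The double $DN$ has a smooth structure, agreeing with the given one on the interiors of facets, in which $N$ is a smooth submanifold with boundary. Every smooth field on $W$ tangent to all facets induces a smooth field on $DN$ tangent to $\del N$.
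\end{lemma}

\begin{proof}
Call a disjoint union of facets a \emph{wall}. To \emph{flatten} a wall, fix a defining function $u$ for it, and replace each chart $(u,y)$ near the wall by $(v,y)$, where $u=\exp(-e^{1/v})$. Since $u$ is a smooth function of $v$, this is a smooth atlas. We have
$$u\,\del_u=v^2e^{-1/v}\,\del_v ,$$
so fields tangent to all facets remain smooth and tangent.

To merge two walls, first flatten both. Near their intersection we get charts $(v_1,v_2,y)$. The $y$-components of the transition maps and of our fields are smooth functions of $y$ plus functions that vanish to infinite order on $\{v_1=v_2=0\}$. The $v$-components of the fields vanish to infinite order there. Now use the charts $(\zeta,y)$, where $\zeta=(v_1+iv_2)^2$ lies in the closed upper half plane. A smooth function vanishing to infinite order on $\{v_1=v_2=0\}$ keeps both properties in these coordinates. So we get a manifold with corners in which the two walls have become one, and our fields are still smooth and tangent to all facets.

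Repeat this until $N$ is one wall and all remaining facets form another. Then $N$ is a smooth manifold with boundary. Flatten $\del N$ and use $(\pm v,y)$ as charts on the double. To infinite order along $v=0$, the transition maps and the fields are those of $\del N\times\R$ that are trivial in the second factor. So their reflections fit together smoothly.
\end{proof}

\boldhead{The action on the ball}
We can now prove the main result.

\begin{mainthm}
For all sufficiently large $m$ there is an injective continuous homomorphism $\Diff_0^\infty(S^2)\to\Diff_0^\infty(B^m)$. The action has no global fixed point.
\end{mainthm}

\begin{proof}
Let $j\ge6$, and apply Lemma \ref{smooth} to the union of facets $B=N\times B^j$ in $W\times B^j$. Our fields act trivially on the second factor. The manifold $B$ is compact and contractible, and its boundary is simply connected by van Kampen's theorem. By the $h$-cobordism theorem it is diffeomorphic to $B^m$, where $m=\dim N+j$.

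Lemmas \ref{extend} and \ref{smooth} give a linear map from smooth vector fields on $S^2$ to smooth vector fields on the closed manifold $DB$ tangent to $\del B$. On the dense open set formed by the interiors of the facets, this map is continuous and preserves brackets. So it is a Lie algebra homomorphism, and it is continuous by the closed graph theorem.

The group $\Diff^\infty(DB)$ is a regular Lie group. A continuous homomorphism from the Lie algebra of a simply connected Lie group to that of a regular Lie group integrates to a smooth group homomorphism \cite[Theorem 8.1]{Mil}. We therefore get a smooth action of the universal cover of $\Diff_0^\infty(S^2)$ on $DB$. It preserves $B$, because the fields are tangent to $\del B$.

By Smale's theorem \cite{Sm}, the group $\pi_1\Diff_0^\infty(S^2)$ is generated by a full turn about an axis. Let $\xi\in\g$ generate this rotation. Since $\SO(3)$ acts on $\mathcal E$, the time $2\pi$ map of $\hat\xi$ is the identity on the dense subset $\mathcal E\times(0,\infty)$ of $W$. This map is defined near the compact invariant set $N$, so it is the identity on $N$. Hence the action on $B$ descends to $\Diff_0^\infty(S^2)$.

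Finally, $\sigma$ gives a map $B\to\Sym^kS^2$ that commutes with rotations. No divisor is fixed by $\SO(3)$, so the action has no global fixed point. In particular it is nontrivial, and it is faithful by simplicity.
\end{proof}

\begin{remark}
The proof gives no useful bound on $m$. It uses the complex structure of $S^2$ in Lemmas \ref{Cx}, \ref{plane} and \ref{tube}, so it does not apply to larger spheres. The following remains open.
\end{remark}

\begin{problem}
For which closed manifolds $M$ with $\chi(M)\ne0$ does $\Diff_0^\infty(M)$ have a nontrivial $C^1$ action on a ball? Is $S^4$ one of them?
\end{problem}

\begin{thebibliography}{99}\small

\bibitem{AC} N. A'Campo, \emph{La fonction z\^eta d'une monodromie}, Comment. Math. Helv. 50 (1975).

\bibitem{Ban} A. Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, 1997.

\bibitem{BM} E. Bierstone and P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997).

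\bibitem{Br} G. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{CM} L. Chen and K. Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. 172 (2023); arXiv:1902.05117.

\bibitem{FP} J. Fern\'andez de Bobadilla and T. Pe{\l}ka, \emph{Symplectic monodromy at radius zero and equimultiplicity of $\mu$-constant families}, Ann. of Math. 200 (2024).

\bibitem{Gh} \'E. Ghys, \emph{Prolongements des diff\'eomorphismes de la sph\`ere}, Enseign. Math. 37 (1991).

\bibitem{GKK} D. Greb, S. Kebekus and S. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. 146 (2010); arXiv:0808.3647.

\bibitem{HRT} S. Haller, T. Rybicki and J. Teichmann, \emph{Smooth perfectness for the group of diffeomorphisms}, J. Geom. Mech. 5 (2013); arXiv:math/0409605.

\bibitem{Hu} S. Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. 19 (2015); arXiv:1307.4447.

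\bibitem{Ko} J. Koll\'ar, \emph{Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem{Ma} K. Mann, \emph{Diffeomorphism groups of balls and spheres}, New York J. Math. 19 (2013); arXiv:1304.2670.

\bibitem{MT} K. Mann and B. Tshishiku, \emph{Realization problems for diffeomorphism groups}, arXiv:1802.00490.

\bibitem{Mi} E. Militon, \emph{\'El\'ements de distorsion de $\Diff_0^\infty(M)$}, Bull. Soc. Math. France 141 (2013).

\bibitem{Mil} J. Milnor, \emph{Remarks on infinite-dimensional Lie groups}, in Relativity, groups and topology II (Les Houches, 1983), North-Holland, 1984.

\bibitem{Ol1} R. Oliver, \emph{Smooth compact Lie group actions on disks}, Math. Z. 149 (1976).

\bibitem{Ol2} R. Oliver, \emph{Weight systems for $\SO(3)$-actions}, Ann. of Math. 110 (1979).

\bibitem{Pa} K. Parkhe, \emph{Smooth gluing of group actions and applications}, Proc. Amer. Math. Soc. 143 (2015); arXiv:1210.2325.

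\bibitem{RS} D. Repov\v{s} and E. \v{S}\v{c}epin, \emph{A proof of the Hilbert--Smith conjecture for actions by Lipschitz maps}, Math. Ann. 308 (1997).

\bibitem{Sm} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959).

\bibitem{Th} R. Thomason, \emph{Homotopy colimits in the category of small categories}, Math. Proc. Cambridge Philos. Soc. 85 (1979).

\end{thebibliography}

\end{document}
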